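\documentclass[a4paper,12pt]{article}
\usepackage{parskip}
\usepackage{amsfonts,amsmath,amssymb,amsthm,enumerate,hyperref}

\title{Instability of fully resonant elliptic fixed points\\ for typical analytic symplectic maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\T}{\mathbb{T}}
\newcommand\id{\operatorname{id}}
\newcommand\const{\mathrm{const}}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{remark}[thm]{Remark}

\begin{document}
\maketitle

\begin{abstract}
In this paper we study a fully resonant elliptic fixed point of a real-analytic
symplectic map in dimension four or higher. Near such a point averaging produces an
adiabatic invariant, which can confine trajectories for exponentially long times.
We prove that the confinement is typically not permanent. Fix any fully resonant
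linear part with no resonance of order eight or less. Then, outside a set of maps
that is both meagre and of measure zero, one non-trivial trajectory converges to the
fixed point in the future and another one in the past. In particular, the point is
Lyapunov unstable. No convexity or integrability is assumed. The same holds for fully
resonant indefinite equilibria of Hamiltonian systems with three or more degrees of
freedom. The proof uses a maximum principle for splitting potentials in place of
estimates of the exponentially small splitting.
\end{abstract}

{\small\textbf{\textit{Keywords:}} elliptic fixed points, adiabatic invariants,
Lyapunov instability, Arnold diffusion}

\section{Introduction}

Stability of an elliptic fixed point of a symplectic map can be understood in two
ways. Effective stability means that nearby trajectories stay close for a very long
time. This is what averaging theory provides, and it is often sufficient in
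applications such as beam dynamics. Lyapunov stability means that they stay close
forever.

The difference is easy to see at a fully resonant point, where an iterate of the map is
tangent to the identity and coincides formally with the flow of an autonomous
Hamiltonian. Gelfreich and Vieiro \cite{GV} compute this Hamiltonian by discrete
averaging and bound the error. When its leading part is definite, they deduce
that trajectories stay at a distance of order $r$ from the fixed point for
$\exp(c/r^2)$ iterates. In the plane KAM curves can make the stability permanent.
In higher dimensions, as they point out, the adiabatic invariant does not decide
the question.

Arnold conjectured that a generic analytic elliptic equilibrium is unstable unless
the energy or the KAM tori separate the phase space \cite[\S1.8]{Ar94}. For smooth maps
unstable examples were constructed by Douady \cite{Do}, and Fayad, Marco and Sauzin
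\cite{FMS} found Gevrey maps with a trajectory attracted by an elliptic point. Kaloshin,
Mather and Valdinoci \cite{KMV} deduced generic instability of resonant points of
smooth four-dimensional maps with convex twist from a diffusion theorem announced by
Mather (see also \cite{KZ}).

Less is known in the analytic category. Bounemoura, Fayad and Niederman
\cite[\S1.4]{BFN} list genericity as open even for resonant frequencies. Fayad
\cite{Fa} gave the first unstable non-resonant examples. Recently Fayad, Paradela,
Saprykina and Seara \cite{FPSS} proved that a non-degenerate locally integrable
Hamiltonian with an indefinite equilibrium and at least five degrees of freedom can be
approximated by unstable ones. Both constructions produce special systems, in which
some of the actions are exact integrals and serve as parameters.

We prove genericity for fully resonant points in every dimension $2d\ge4$. The linear
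part is fixed and is only required to have no resonance of order eight or less. The
instability holds both for a residual set of analytic maps and almost surely, for any
signature of the twist. Moreover, it is realized by trajectories asymptotic to the
fixed point.

These trajectories follow a normally hyperbolic cylinder that ends at the fixed point,
by the mechanism of Arnold \cite{Ar64}. We find the cylinder using resonances of rapidly
increasing orders, in the spirit of \cite{KZ18}. The geometry for $d=2$ was studied in
\cite{GSV}. The idea that drift is obstructed only by invariant curves is due to Moeckel
\cite{Mo} and Le Calvez \cite{LC}. We use the scattering maps of \cite{DLS} and, as in
\cite{GLS}, Poincar\'e recurrence.

The main difficulty is to remove uncountably many possible obstructions with an analytic
perturbation, which inevitably changes all invariant curves. In the smooth case Cheng and
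Yan \cite{CY} labelled the curves by area and counted dimensions. Gelfreich and Turaev
\cite{GT} treated analytic maps by approximating localized two-parameter deformations and
comparing areas. We borrow both ideas. The theorem of \cite{GT}, however, requires
scattering maps defined on the whole cylinder, and the results of \cite{CL,DZ} concern
small perturbations of a fixed a priori unstable system. Here the splitting is
exponentially small, its shape is unknown and tangencies are to be expected. Our
replacement is a comparison of splitting potentials based on a maximum principle.

Section~\ref{Se:results} contains the statements. In Section~\ref{Se:drift} we prove
typical drift for maps close to a rotator coupled with a pendulum. In
Section~\ref{Se:reduction} we find such a map at every small distance from the fixed
point. Finally, in Section~\ref{Se:asymptotic} we join the different scales.

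\section{Fully resonant fixed points\label{Se:results}}

\subsection{The adiabatic invariant}

For $z=(x,y)\in\R^{2d}$ let $I_j=\frac12(x_j^2+y_j^2)$ and let $\vartheta_j$ be the
conjugate angles, so that $\Omega=dy\wedge dx=dI\wedge d\vartheta$. The vector field $X_H$
is defined by $\Omega(X_H,\cdot)=-dH$ and its flow is denoted by $\Phi^t_H$. We fix a
linear map $L:\vartheta\mapsto\vartheta+\omega$ which is {\em fully resonant}, i.e.,
$\omega\in2\pi\Q^d$. Its resonances form the lattice
$\mathcal L=\{k\in\Z^d:k\cdot\omega\in2\pi\Z\}$. We assume that
\begin{equation}\label{Eq:order}
|k|\ge9\quad\text{for all non-zero $k\in\mathcal L$,}
\end{equation}
where $|k|$ is the $\ell^1$-norm.

Every analytic symplectic germ with linear part $L$ can be written uniquely as
$f_S=L\circ\Psi_S$, where $S=O(|z|^3)$ and $\Psi_S:(x,y)\mapsto(\bar x,\bar y)$ is given by
\[
\bar x=x+\partial_{\bar y}S(x,\bar y),\qquad y=\bar y+\partial_xS(x,\bar y).
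\]
We fix any $R_0>0$ and take $S$ from the separable Banach space $\mathcal B$ of real series
$\sum_{|\alpha|\ge3}S_\alpha z^\alpha$ with $\sum|S_\alpha|R_0^{|\alpha|}<\infty$.

By the resonant normal form theorem (see \cite[\S6]{GV} and the references there), an
analytic canonical change of variables makes $f_S$ equal to $L\circ\Phi^1_h$ up to any
prescribed order. The change depends on a finite jet of $S$ only, and $h$ is an
$L$-invariant polynomial. In the cone $\mathcal C=\{I:I_j>0\}$ we can write
\begin{equation}\label{Eq:h}
h=\tfrac12\langle AI,I\rangle+\sum_{\nu\ge5}h_\nu(\vartheta,I).
\end{equation}
We will use only the following two properties.
\begin{enumerate}[(N1)]
\item The term $h_\nu$ is analytic and homogeneous of degree $\nu/2$ in $I\in\mathcal C$.
It contains $e^{ik\cdot\vartheta}$ only if $k\in\mathcal L$ and $\nu-4\ge\frac59|k|$.
\item The term $h_\nu$ depends analytically on the $\nu$-jet of $S$. Changing the quartic
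terms of $S$ we can change $A$ arbitrarily. For $0\ne k\in\mathcal L$, changing the terms of
degree $|k|$ we can add $\operatorname{Re}(c\,m_k(I)e^{ik\cdot\vartheta})$ to $h_{|k|}$,
where $m_k>0$ and $c\in\C$ is arbitrary.
\end{enumerate}
The inequality in (N1) follows from $\nu\ge|k|$ and \eqref{Eq:order}. For (N2) one adds
resonant monomials to $S$.

If $\langle AI,I\rangle\ne0$ on $\overline{\mathcal C}\setminus\{0\}$, the adiabatic
invariant $h$ has a strict extremum at the origin. This open condition is the source of the
exponentially long stability.

\subsection{Instability of typical maps}

We call a subset of $\mathcal B$ {\em negligible\/} if it is covered by countably many closed
sets $\mathcal N_i$ with the following property: there is a finite-dimensional space
$V_i\subset\mathcal B$ of polynomials such that $\mathcal N_i$ meets every translate of $V_i$
in a set of Lebesgue measure zero.

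A negligible set is meagre. By Fubini's theorem it has probability zero whenever the
coefficients $S_\alpha$ are independent random variables with densities. A locally
negligible set is negligible, because $\mathcal B$ is separable. The zero set of a
non-trivial analytic function of a finite jet is negligible too.

\begin{thm}[Maps]\label{Thm:maps}
Let $d\ge2$ and let $L$ be fully resonant and satisfy \eqref{Eq:order}. For every
$S\in\mathcal B$ outside a negligible set there are points $z_\pm\ne0$ such that
\[
f_S^{n}(z_+)\to0\quad\text{and}\quad f_S^{-n}(z_-)\to0\qquad\text{as $n\to+\infty$}.
\]
In particular, the origin is Lyapunov unstable.
\end{thm}

\begin{thm}[Flows]\label{Thm:flows}
Let $n\ge3$ and let $\omega\in\R^n$ be proportional to an integer vector with components of
both signs. Suppose that $\mathcal L=\{k\in\Z^n:k\cdot\omega=0\}$ satisfies
\eqref{Eq:order}. For every $S\in\mathcal B$ (in $2n$ variables) outside a negligible set,
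the Hamiltonian $H=\omega\cdot I+S$ has a non-constant solution that tends to the origin as
$t\to+\infty$, and another one that does so as $t\to-\infty$.
\end{thm}

The sign condition is necessary, as otherwise $H$ or $-H$ is a Lyapunov function.

\section{Drift along a normally hyperbolic cylinder\label{Se:drift}}

\subsection{Maps close to a rotator and a pendulum}

Consider the canonical pairs $(\theta,J)$, $(\varphi,\eta)$ and the Hamiltonian
\begin{equation}\label{Eq:model}
H_*=\frac\alpha2J^2+\frac\beta2(\eta+bJ)^2+c\cos\varphi,\qquad\alpha\ne0,\quad\beta c>0,
\end{equation}
on $D=\T^2\times\{|J|\le7,\ |\eta|\le R\}$, where $R$ is so large that $|\eta|<R-1$ on the
separatrices. We fix a smoothness $l$ sufficient for the KAM and Sard theorems below. Each of
our constructions loses only a bounded number of derivatives. An exact symplectic map $g$
defined on $D$ is an {\em $\epsilon$-model\/} if
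\[
g=\mathcal R\circ\bigl(\id+\Lambda(X_{H_*}+e)\bigr),\qquad0<\Lambda<\epsilon,\quad
\|e\|_{C^l}<\epsilon,
\]
where $\mathcal R$ is any rotation in $\theta$. For $N=\lfloor1/\Lambda\rfloor$ the iterate
$G=g^N$ is $O(\epsilon)$-close in $C^l$ to $\mathcal R^N\circ\Phi^1_{H_*}$. The latter maps
belong to a compact family. So the following classical results apply once $\epsilon$ is small
in terms of $H_*$.

{\em Normal hyperbolicity\/} \cite{HPS,DLS}. Near $\{\varphi=0,\ \eta=-bJ,\ |J|\le6\}$ the map
$g$ has a locally invariant normally hyperbolic cylinder, which contains every trajectory that
stays near it. Let $F$ be the restriction of $g$. On the cylinder we replace $J$ by the
integral of the area density from $0$ to $J$, so the area form is $dJ\wedge d\theta$. The
stable and unstable manifolds are smoothly foliated by the leaves $W^{s}(x)$ and $W^u(x)$. The
projections $\pi^{s,u}$ along the leaves satisfy
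\begin{equation}\label{Eq:pullback}
\Omega|_{W^{s,u}}=(\pi^{s,u})^*(dJ\wedge d\theta).
\end{equation}
These objects depend smoothly on parameters. Their derivatives with respect to a parameter
$\mu$ depend continuously on $(g,\partial_\mu g)$ and linearly on $\partial_\mu g$.

{\em KAM theorem\/} \cite{Po}. On the cylinder $G$ is a nearly integrable twist map. Every
strip of height $\frac12$ contains a set of positive area formed by essential invariant circles
on which $G$ is minimal. We call them {\em KAM curves}. By exactness a KAM curve meets its image
under $F$, so by minimality it is $F$-invariant. Let $C$ be the compact annulus between two KAM
curves close to $J=\pm5$.

{\em Birkhoff's theorem\/} \cite{Ma}. If an invariant open annulus of an area-preserving twist
map contains a neighbourhood of one end and avoids a neighbourhood of the other, then its
frontier is a Lipschitz graph. By an {\em invariant curve\/} we mean an $F$-invariant Lipschitz
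graph $J=\gamma(\theta)$. The maps $G^{\pm j}$ preserve the order on $\gamma$, and for fixed $j$
they are $C^1$-close to shears of slope $\pm j\alpha$. Hence the Lipschitz constants of all
invariant curves tend to zero with $\epsilon$.

\subsection{Splitting potentials}

Let $(t,E)$ be the time and the energy of the pendulum
$\frac\beta2(\eta+bJ)^2+c(\cos\varphi-1)$ near the arc $|t|\le3$ of its upper separatrix, and let
$\varpi\in[0,2\pi)$ be the angle of $\mathcal R^N$. In the canonical coordinates
\[
q=\bigl(\theta-b\varphi-(\varpi+\alpha J)t,\ t\bigr),\qquad
p=\bigl(J,\ E+\varpi J+\tfrac\alpha2J^2\bigr)
\]
the map $\mathcal R^N\circ\Phi^1_{H_*}$ is the translation $T:q_2\mapsto q_2+1$. Multiply the
generating function of the exact near-identity map $G\circ T^{-1}$ by a cut-off function of
$q_2$. This gives a canonical change equal to $\id$ near $q_2=0$ and to $G\circ T^{-1}$ near
$q_2=1$. After this change $G=T$ near $q_2=0$. When $g$ varies in a small neighbourhood we keep
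$N$ and $\varpi$ fixed.

The sheets of $W^u$ and $W^s$ that follow the upper separatrix now extend $T$-periodically to
hypersurfaces $p_2=e^{u,s}(q,p_1)$. For $x\in C$ with $|J|\le3$ let $\iota^{u,s}(x,t)$ be the point
of $W^{u,s}(x)$ with $q_2=t$. Then $\iota^{u,s}(Gx,t+1)=T\iota^{u,s}(x,t)$. For $-1\le t\le2$ the
$(q_1,p_1)$-component of $\iota^{u,s}(\cdot,t)$ is $C^1$-close to a shear. Let
\[
\Delta(x,t)=\bigl(p_2-e^s(q,p_1)\bigr)\big|_{(q,p)=\iota^u(x,t)}.
\]
By {\em homoclinic points\/} we mean zeros of $\Delta$. A zero is {\em regular\/} if
$\partial_t\Delta\ne0$. Near a regular zero the homoclinic points form a graph over $x$, and
$x\mapsto\pi^s\iota^u(x,t(x))$ is a local {\em scattering map}. It preserves area by
\eqref{Eq:pullback}.

Let $\gamma\subset\{|J|\le2\}$ be an invariant curve. Its Lipschitz constant is small, so
$W^u(\gamma)$ and $W^s(\gamma)$ are Lipschitz graphs over $q$. They are Lagrangian by
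\eqref{Eq:pullback}. Thus they are given by $p=\nabla\sigma^{u,s}(q)$ with
$\sigma^{u,s}\in C^{1,1}(\R^2)$. As in \cite{El}, we consider the {\em splitting potential\/}
$\Sigma=\sigma^u-\sigma^s$. Its critical points are homoclinic points.

\begin{lemma}[Periodicity]
The function $\Sigma$ is $2\pi$-periodic in $q_1$ and $1$-periodic in $q_2$. In particular, it
attains its maximum.
\end{lemma}

\begin{proof}
The form $\lambda=J\,d\theta+\eta\,d\varphi$ is closed on $W^{u,s}(\gamma)$. So its integral over
a $q_1$-cycle in either manifold equals $\int_\gamma\lambda$. Since $\lambda-p\,dq$ is closed in the
chart, $\Sigma$ is periodic in $q_1$.

Now lift $\theta$ to $\R$. Write $G^*\lambda-\lambda=da$, and $\lambda=d\ell^{u,s}$ on
$W^{u,s}(\gamma)$ with $\ell^u=\ell^s$ on $\gamma$. The functions $\ell^{u,s}\circ G-\ell^{u,s}-a$ are
constant, and the two constants are equal because they agree on $\gamma$. In the chart
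$\lambda=p\,dq+d\ell$, and $a-\ell\circ G+\ell$ is constant near $q_2=0$, where $G$ is a translation.
Therefore this translation adds the same constant to both functions
$\sigma^{u,s}=\ell^{u,s}-\ell$.
\end{proof}

\subsection{Typical drift}

Let $g_S$ be a family of $\epsilon$-models, where $S$ runs over an open subset of $\mathcal B$. We call
it {\em flexible\/} if there is a space of polynomials $\mathcal Q\subset\mathcal B$ with two properties.
First, for $Q_1,\dots,Q_j\in\mathcal Q$ the map $(\mu,z)\mapsto g_{S+\mu\cdot Q}(z)$ is $C^l$ and
depends continuously on $S$. Second, for every $S$ and every smooth $P$ supported in the interior of
$D$, the field $X_P\circ g_S$ is a $C^{l-1}$-limit of directional derivatives $\partial_Qg_S$ with
$Q\in\mathcal Q$.

\begin{thm}[Drift]\label{Thm:drift}
For every $H_*$ there is $\epsilon>0$ with the following property. Let $g_S$ be a flexible family of
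$\epsilon$-models. Then, for $S$ outside a negligible set, every open $F$-invariant set $U\subset C$
which is mapped into itself by the scattering maps and contains an essential invariant circle in
$\{|J|<2\}$ contains all KAM curves in $\{|J|<2\}$.
\end{thm}

We prepare the proof with two lemmas. Both use the following observation. The trajectory of a
homoclinic point tends to $C$ in both directions. Hence a sufficiently small ball $B$ around the point
is disjoint from $C$, from the backward $g$-iterates of the sheet $W^u\cap B$ and from the forward
iterates of the sheet $W^s\cap B$. We call such a ball {\em small}. If $P$ is supported in $B$, then
\begin{equation}\label{Eq:local}
\parbox{0.85\textwidth}{the deformation $\Phi_P^\mu\circ g$ does not change $C$, $F$ or the leaves of
$W^s\cap B$, and it moves the leaves of $W^u\cap B$ by $\Phi^\mu_P$.}
\end{equation}

\begin{lemma}[Transversality]\label{Le:trans}
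For $S$ outside a negligible set the following holds over $\{|J|\le3\}$.
\begin{enumerate}[(a)]
\item Homoclinic points are isolated on every unstable leaf and on every stable leaf.
\item Zero is a regular value of $(\Delta,\partial_t\Delta)$.
\item Every invariant curve has an irrational rotation number.
\end{enumerate}
\end{lemma}

\begin{proof}
We use parametric transversality (cf.\ \cite{Ze}). Suppose that, at a given point and for a given $S$,
finitely many deformations $\Phi^{\mu_i}_{P_i}\circ g_S$ make a finite-dimensional evaluation map a
submersion. By flexibility the same is true for some polynomial directions $Q_i$, and it remains true
for nearby points and nearby $S$. By Sard's theorem, the closed set of nearby $S$ for which
transversality fails in a compact neighbourhood of the point meets every translate of
$\operatorname{span}(Q_i)$ in a null set. Countably many such neighbourhoods suffice.

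The transversality of $(\Delta,\dots,\partial_t^j\Delta)$ to zero does not depend on the choice of a
defining function $\rho$ of $W^s$ or on the parametrization of the leaves. By \eqref{Eq:local} the
variation of $\rho|_{W^u}$ is $X_P\rho=-X_\rho P$. Since $X_\rho\ne0$, this function can have any
$3$-jet at a homoclinic point. For $j=1$ we get (b). For $j=3$ we get four functions of three variables
without common zeros, which gives (a) for unstable leaves. Stable leaves are treated symmetrically.

A function $P$ supported near one point of an orbit of minimal period $n$ moves $g^n$ at this point in
any direction. A function supported near a heteroclinic point of two hyperbolic periodic orbits moves
the unstable manifold in any direction and keeps the stable one. So, outside a negligible set, periodic
orbits in $C$ have no multiplier $1$ and heteroclinic orbits in $C$ between hyperbolic periodic orbits
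are transverse.

Suppose that an invariant curve has a rational rotation number. At a periodic point the derivative
preserves the extreme rays of the right tangent cone of the curve. Hence its multipliers along $C$ are
positive and the point is hyperbolic. There are finitely many such points, and the arcs between them
consist of heteroclinic points. This contradicts transversality and proves (c).
\end{proof}

The next lemma is the central step of the paper.

\begin{lemma}[Isolated maxima]\label{Le:max}
For $S$ outside a negligible set and for every invariant curve $\gamma\subset\{|J|\le2\}$, there is a
bounded open set $\mathcal O\subset\R^2$ such that $\Sigma$ attains its maximum in $\mathcal O$ but not on
$\partial\mathcal O$.
\end{lemma}

\begin{proof}
On the plane $\R^2$ we also use the coordinates $(\theta,t)$, in which $q$ is the base point of
$\iota^u((\theta,\gamma(\theta)),t)$. Let $\phi$ be the circle map induced by $G$ on $\gamma$.

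{\bf 1. A small continuum of maxima.} Suppose that $S$ satisfies Lemma~\ref{Le:trans} and that
$\mathcal O$ does not exist for some $\gamma$. By (c) the map $\phi$ has a unique minimal set
$\mathcal K$, which is the circle or a Cantor set. Fix a maximum point. Its component in the set of
maxima within any closed disc centred at it reaches the boundary of the disc, since otherwise
$\mathcal O$ would exist. Let $X_\infty$ be the union of these continua.

We claim that the interval $\theta(X_\infty)$ has a point of $\mathcal K$ in its interior. Otherwise it is
bounded, the lengths of its forward and backward iterates tend to zero, and $t$ is unbounded on
$X_\infty$. Translating distant parts of $X_\infty$ to $0\le t\le1$ and passing to a limit, we obtain a
segment of an unstable leaf that consists of homoclinic points. This contradicts (a).

So some continuum of maxima has points on both sides of a line $\theta=\theta_0\in\mathcal K$. By (a) it
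meets the line in finitely many points. It contains a subcontinuum that joins the two sides of any
sufficiently thin strip around the line within the strip. This subcontinuum is close to one of those
points. After a translation by a power of $T$ we get a continuum $X$ of maxima such that
\begin{equation}\label{Eq:special}
\parbox{0.85\textwidth}{$\phi$ has an irrational rotation number, $X$ lies in a small ball with centre in
$0\le t\le1$, and the interior of $\theta(X)$ meets $\mathcal K$.}
\end{equation}
Let $\mathcal Z$ be the space of all triples $(S,\gamma,X)$, where $\gamma\subset\{|J|\le2\}$ is an
invariant curve of $g_S$ and $X\subset\T\times[-1,2]$ is a continuum of maxima of $\Sigma$. We use the
uniform metric for $\gamma$ and the Hausdorff metric for $X$. The space is separable. Its defining
conditions are closed and $(\gamma,X)$ ranges over a compact set, so the projection to $S$ is a closed
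map. It is therefore enough to show that a triple $(S^0,\gamma^0,X^0)$ satisfying \eqref{Eq:special} has a
closed neighbourhood $\mathcal Z_0$ with negligible projection.

{\bf 2. Choice of the deformation.} Take three points $\theta_1,\theta_2,\theta_3\in\mathcal K$ inside
$\theta(X^0)$. Let $v(\theta)=(\theta,\theta^2)$ and $v_i=v(\theta_i)$. The points $v_i$ are not collinear.
So there is $\rho>0$ such that for every $\mu\in\R^2$
\begin{equation}\label{Eq:ij}
\mu\cdot(v_j-v_i)\ge10\rho|\mu|\qquad\text{for some $i,j$}.
\end{equation}
Choose open intervals $\mathcal I_i\ni\theta_i$, with closures inside $\theta(X^0)$, on which
$|v-v_i|<\rho$. Since $\mathcal K$ is the only minimal set, there is $n$ such that every backward orbit of
$\phi$ visits each $\mathcal I_i$ within $n$ steps. The same holds for pseudo-orbits with sufficiently
small jumps.

Take smooth functions $P=(P_1,P_2)$, supported in the small ball, with $|P+v(\theta)|<\rho$ on $X^0$. Let
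$\kappa>0$ be small, and take polynomials $Q=(Q_1,Q_2)$ such that $\partial_{Q_i}g_{S^0}$ is
$\kappa$-close to $X_{P_i}\circ g_{S^0}$. Below, the constants in $O(\cdot)$ do not depend on $\kappa$, and
$\mathcal Z_0$ is chosen small after $\kappa$ and $Q$.

Let $\bar\gamma$ denote the mean value of $\gamma$. We claim that if $(S,\gamma,X)$ and $(S',\gamma',X')$
belong to $\mathcal Z_0$ and $S-S'=\mu\cdot Q$, then
\begin{equation}\label{Eq:lip}
|\bar\gamma-\bar\gamma'|\ge\kappa|\mu|.
\end{equation}
The lemma follows from this claim. Indeed, it shows that the projection of $\mathcal Z_0$ meets each plane
parallel to $Q_1,Q_2$ in a Lipschitz image of a subset of $\R$. Suppose that \eqref{Eq:lip} fails. Then
$\mu\ne0$, and we may assume $|\mu|\le\kappa$. Let $w$ be a periodic function with
\[
dw/d\theta=\gamma-\gamma'-(\bar\gamma-\bar\gamma').
\]

{\bf 3. Variation of generating functions.} Let $\iota$ be one of the maps $\iota^u$, $\iota^s$, $G|_C$. In
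each case $\iota^*\Omega=dJ\wedge d\theta$ does not depend on $S$. So the forms
$\Omega(\partial_{Q_i}\iota,d\iota)$ are closed. Let $\chi=(\chi_1,\chi_2)$ be their primitives.

For $0\le\tau\le1$ put $S_\tau=S'+\tau\mu\cdot Q$ and $\gamma_\tau=\gamma'+\tau(\gamma-\gamma')$. The
curve $\gamma_\tau$ need not be invariant, but its Lipschitz constant is small. So the map $\iota$ of
$S_\tau$ sends it (or $\gamma_\tau\times[-1,2]$) to a Lagrangian graph $p=\nabla\sigma_\tau(q)$. For any
family $j_\tau=(q_\tau,\nabla\sigma_\tau\circ q_\tau)$ the chain rule gives
\[
\Omega(\partial_\tau j_\tau,dj_\tau)=d\bigl((\partial_\tau\sigma_\tau)\circ q_\tau\bigr).
\]
In our case the left-hand side is $(\gamma-\gamma')d\theta+\mu\cdot d\chi$. Integrating in $\tau$ we get,
for bounded $q$,
\begin{equation}\label{Eq:var}
\sigma_1(q)-\sigma_0(q)=\int_0^1\bigl(w(\theta_\tau)+\mu\cdot\chi\bigr)d\tau+\const+O(\kappa|\mu|).
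\end{equation}
Here $\theta_\tau=\theta_\tau(q)$ is the angle of the point of $\gamma_\tau$ whose image lies over $q$, and
$\chi$ is evaluated at this point for $S_\tau$. The error comes from $\bar\gamma-\bar\gamma'$. The
computation is valid for smooth curves and extends to Lipschitz ones by uniform approximation.

We find $\chi$ from \eqref{Eq:local}. For the deformation generated by $P$ the map $G|_C$ does not change.
The chart does change, and near $X^0$ its variation is generated by some functions $P'$. Up to constants,
$\chi^s=-P'\circ\iota^s$ and $\chi^u=-(P+P')\circ\iota^u$. A reparametrization of the leaves contributes
nothing, by \eqref{Eq:pullback}. At points of $X^0$ the two manifolds meet and $P'$ cancels in
$\chi^u-\chi^s$. Passing from $P$ to $Q$ and shrinking $\mathcal Z_0$, we can normalize the primitives so
that
\begin{equation}\label{Eq:chi}
\chi=O(\kappa)\ \text{ for $\iota=G|_C$},\qquad|\chi^u-\chi^s-v_i|\le3\rho.
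\end{equation}
The second bound holds for all $\tau$ when $q$ is a point of $X$ or $X'$ over $\mathcal I_i$.

{\bf 4. The maximum principle.} Both $\gamma$ and $\gamma'$ are invariant. So for $\iota=G|_C$ the equation
\eqref{Eq:var} reads
\[
w(\theta)=\int_0^1w(\theta_\tau)\,d\tau+\const+O(\kappa|\mu|).
\]
Evaluating it at a maximum and at a minimum of $w$, we see that the constant is $O(\kappa|\mu|)$. Hence for
every $\theta$ there is $\tau$ with $w(\theta_\tau)\ge w(\theta)-O(\kappa|\mu|)$, and another one with the
opposite estimate. All the points $\theta_\tau$ are close to the preimage of $\theta$ under the circle map
of $\gamma^0$. Starting from the extrema of $w$ and making at most $n$ steps, we find $a\in\mathcal I_i$ and
$a'\in\mathcal I_j$, with $i,j$ from \eqref{Eq:ij}, such that
\begin{equation}\label{Eq:near}
w(a)\le\min w+O(\kappa|\mu|),\qquad w(a')\ge\max w-O(\kappa|\mu|).
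\end{equation}

{\bf 5. Comparison of the potentials.} The continua $X$ and $X'$ are close to $X^0$, so their projections
cover the three intervals. Take $q\in X$ with $\theta^u_1(q)=a$ and $q'\in X'$ with $\theta^u_0(q')=a'$.

Since $dw/d\theta$ is Lipschitz, \eqref{Eq:near} implies that $|dw/d\theta|^2=O(\kappa|\mu|)$ at $a$. The
correspondence between $\theta_\tau^u$ and $q_1$ is uniformly bi-Lipschitz, so
$|\theta^u_\tau(q)-a|=O(|\gamma(a)-\gamma'(a)|+|\mu|)$. Taylor's formula now gives
$w(\theta_\tau^u(q))\le\min w+O(\kappa|\mu|)$ for all $\tau$. In the same way
$w(\theta_\tau^u(q'))\ge\max w-O(\kappa|\mu|)$. For the stable manifolds we use only
$\min w\le w(\theta^s_\tau)\le\max w$. Subtracting \eqref{Eq:var} for $\iota^s$ from \eqref{Eq:var} for
$\iota^u$ and using \eqref{Eq:chi}, we get, with the same constant in both lines,
\[
\begin{split}
(\Sigma-\Sigma')(q)&\le\const+\mu\cdot v_i+3\rho|\mu|+O(\kappa|\mu|),\\
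(\Sigma-\Sigma')(q')&\ge\const+\mu\cdot v_j-3\rho|\mu|-O(\kappa|\mu|).
\end{split}
\]
For small $\kappa$, \eqref{Eq:ij} implies $(\Sigma-\Sigma')(q')>(\Sigma-\Sigma')(q)$. This is impossible,
because $q$ maximizes $\Sigma$ and $q'$ maximizes $\Sigma'$. Thus \eqref{Eq:lip} holds.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:drift}]
Let $S$ satisfy Lemmas~\ref{Le:trans} and~\ref{Le:max}. Let $U_0$ be the component of $U$ that contains the
given circle. Suppose that a KAM curve in $\{|J|<2\}$ is not contained in $U$. By minimality it is disjoint
from $U$. Assume that it lies above the circle, the other case being symmetric.

{\bf 1. The barrier.} Consider the component of $C\setminus U_0$ that contains this KAM curve. Its
complement is an invariant annulus, so its frontier $\gamma$ is an invariant curve by Birkhoff's theorem.
Since $\gamma\subset\partial U_0$, we have $\gamma\cap U=\emptyset$. A component of a compact set has
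arbitrarily small neighbourhoods whose boundaries miss the set. Hence every neighbourhood of $\gamma$ contains
a smooth essential simple closed curve $\gamma_1\subset U_0$.

{\bf 2. Singular homoclinic points.} By (b) the homoclinic points form a surface $\Gamma$, and the
non-regular ones form a curve $\Gamma_0\subset\Gamma$. By \eqref{Eq:pullback} the maps $\pi^u|_\Gamma$ and
$\pi^s|_\Gamma$ have the same Jacobian. It is a non-zero multiple of $\partial_t\Delta$, so it vanishes exactly
to first order on $\Gamma_0$.

Call a point of $\Gamma_0$ exceptional if it is critical for $\pi^s|_{\Gamma_0}$, or if it lies on the relative
boundary of $\Gamma_0\cap(\pi^s)^{-1}(\gamma)$. By (a) the exceptional points form a closed nowhere dense
subset of $\Gamma_0$. If a point of $\Gamma_0\cap(\pi^s)^{-1}(\gamma)$ is not exceptional, then
$\pi^s|_\Gamma$ has a fold there, and the image of the fold line is an arc of $\gamma$. So a neighbourhood of
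the point is mapped to one closed side of $\gamma$.

Fix a bounded range of $t$. By Sard's theorem we can replace $\gamma_1$ by a nearby parallel curve transverse
to $\pi^u|_{\Gamma_0}$. Then finitely many points of $\Gamma_0$ in this range lie over $\gamma_1$. After a
further small shift none of them is exceptional.

{\bf 3. Crossing the barrier.} Sard's theorem holds for $C^{1,1}$ functions of two variables \cite{Ba}. So
$\Sigma$ has a regular value between $\max_{\partial\mathcal O}\Sigma$ and $\max\Sigma$. A component of this
level in $\mathcal O$ is a $C^1$ Jordan curve, and $\nabla\Sigma$ has non-zero degree on the disc $\mathcal D$
that it bounds. On $W^u$ consider the continuous map
\[
\Xi=\bigl(p_1-\partial_1\sigma^s(q),\ \Delta\bigr).
\]
At a homoclinic point the sign of $\Xi_1$ shows whether its image under $\pi^s$ is above, on or below $\gamma$.
On $W^u(\gamma)$ the mean value theorem gives
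$\Xi=(\partial_1\Sigma,\ \partial_2\Sigma-e\,\partial_1\Sigma)$ with a continuous function $e$. Thus $\Xi$ also
has non-zero degree on $\mathcal D$.

Parametrize the lift of $\gamma_1$ by $s\in\R$. The map $(s,t)\mapsto(\theta(s),t)$ is proper and has degree
one. If $\gamma_1$ is close to $\gamma$, then $\Xi\circ\iota^u(\gamma_1(s),t)$ has non-zero degree on the
preimage of $\mathcal D$. Choose $\gamma_1$ as in Step~2 for the range of $t$ covered by $\mathcal D$. The
Leray--Schauder continuation principle, applied to $\Xi=(\delta,0)$ with $|\delta|\le\delta_0$, gives a
continuum $Y\subset\Gamma$ over $\gamma_1$ such that $\pi^s(Y)$ has points on both sides of $\gamma$.

The regular points of $Y$ are sent into $U$, so their images are not on $\gamma$. The other points are finite
in number, and a neighbourhood of each is sent to one closed side of $\gamma$. Since $Y$ is connected, all of
$\pi^s(Y)$ lies on one closed side. This contradiction proves the theorem.
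\end{proof}

\section{Reduction to a pendulum near the fixed point\label{Se:reduction}}

We now find a flexible family at distance $r$ from the origin for every small $r$. We work near a ray on
which $d-1$ resonances meet, and eliminate the $d-2$ strongest ones.

\subsection{A hierarchy of resonances}

Given a basis $k_1,\dots,k_d$, let $|k|_j$ be the distance from $k$ to the real span of
$k_1,\dots,k_{j-1}$ in the norm $|\cdot|$.

\begin{lemma}[Choice of the ray]\label{Le:basis}
If $\det A\ne0$, there are a basis $k_1,\dots,k_d$ of $\Z^d$ and $I_*\in\mathcal C$ such that for all $j<d$
\[
k_j\in\mathcal L,\quad\langle Ak_j,I_*\rangle=0,\quad|k_j|_j\ge100d\sum_{i<j}|k_i|,\quad
|k_j|\le1.01\,|k_j|_j.
\]
\end{lemma}

\begin{proof}
Suppose that $k_1,\dots,k_{j-1}\in\mathcal L$ are part of a basis and that the cone
$\mathcal C'=\{I\in\mathcal C:\langle Ak_i,I\rangle=0,\ i<j\}$ is not empty. Its dimension is
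$m=d-j+1\ge2$. The quotient of $\Z^d$ by these vectors is $\Z^m$. The group $\Z^d/\mathcal L$ is cyclic, say
of order $n$. So in a suitable basis the image of $\mathcal L$ is $\{x\in\Z^m:n\mid x_m\}$.

The classes $k$ for which $\langle Ak,\cdot\rangle$ changes sign on $\mathcal C'$ form a non-empty open cone in
$\R^m$. This cone contains arbitrarily long primitive vectors with $n\mid x_m$. Indeed, take $|x_1|$ to be a
large prime and $x_m$ a multiple of $n$ not divisible by $x_1$. Let $k_j$ represent such a vector. Adding
multiples of the previous vectors we get $|k_j|\le|k_j|_j+\sum_{i<j}|k_i|$. By convexity
$\langle Ak_j,\cdot\rangle$ vanishes somewhere in $\mathcal C'$. After $d-1$ steps we complete the basis.
\end{proof}

Excluding a negligible set, we assume that for every basis of $\Z^d$ all leading principal minors of
$K=(\langle Ak_i,k_j\rangle)$ are non-zero. The basis of Lemma~\ref{Le:basis} serves for all nearby $A$,
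with $I_*$ analytic in $A$. Let
\[
\varphi_j=k_j\cdot\vartheta,\qquad I=r^2\Bigl(I_*+\sum p_jk_j\Bigr).
\]
In these variables $L$ rotates $\varphi_d$ only, and $\Phi^1_h$ is the time-$r^2$ map of
\[
r^{-4}h=\const+\omega_*p_d+\tfrac12\langle Kp,p\rangle+\sum_{\nu\ge5}r^{\nu-4}h_\nu
\Bigl(\vartheta,I_*+\sum p_jk_j\Bigr),
\]
where $\omega_*=\langle Ak_d,I_*\rangle\ne0$.

\subsection{Formal reduction}

We work with formal series in $r^{1/2^d}$ and $p$ that have finitely many harmonics at each power of $r$.
The {\em order\/} of a series is its least exponent of $r$, and $o(1)$ stands for a series of positive order.

A harmonic $e^{im\cdot\varphi}$ with $m_d\ne0$ has the divisor $\omega_*m_d+\langle Km,p\rangle$, which is
an invertible series. We remove these harmonics order by order with Lie transformations. They commute with
$L$. A bound of the form ``the harmonic $k$ has order at least $\|k\|$'', where $\|\cdot\|$ is a seminorm, is
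preserved by Poisson brackets. So the result $H_1$ inherits the bound in (N1). From now on nothing depends on
$\varphi_d$. We omit constants and constant multiples of $p_d$, as they only generate rotations of
$\varphi_d$.

Suppose inductively that $H_j$ depends on $(\varphi_i,p_i)_{i\ge j}$ and has the following properties:
\begin{itemize}
\item $H_j=\frac12\langle K_jp,p\rangle+o(1)$, and the leading principal minors of $K_j$ are non-zero;
\item the harmonic $k=\sum_{j\le i<d}m_ik_i$ has order at least $s_j|k|_j$, where
$s_j=\frac59-\frac{j-1}{100d}>0.54$.
\end{itemize}
Note that
\begin{equation}\label{Eq:two}
2s_j|k_j|_j>|k_j|.
\end{equation}

{\bf 1. Scaling.} Shift $p_j,\dots,p_{d-1}$ by series $o(1)$ in $r$ so that the mean value of $H_j$ has no
terms linear in them. Let $a_j>0$ be the order of the coefficient of $e^{i\varphi_j}$ at $p=0$. Suppose that
\begin{equation}\label{Eq:aj}
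a_j\le|k_j|.
\end{equation}
Substitute $p\mapsto r^{a_j/2}p$ and divide by $r^{a_j}$. Every harmonic other than $0,\pm k_j$ has
$|k|_j\ge2|k_j|_j$, so its order exceeded $a_j$ by \eqref{Eq:two}. The terms of the harmonics $\pm k_j$ that
contain $p$ had order greater than $a_j/2$, and the substitution adds at least $a_j/2$. After a shift of
$\varphi_j$ the Hamiltonian therefore becomes
\begin{equation}\label{Eq:pend}
\tfrac12\langle K_jp,p\rangle+c_j\cos\varphi_j+o(1),\qquad c_j\beta_j>0,
\end{equation}
where $\beta_j$ is the first diagonal entry of $K_j$. If $k$ is not a multiple of $k_j$, then
$|k|_j\ge|k|_{j+1}\ge100d|k_j|$. So its new order is at least
$s_j|k|_{j+1}-|k_j|\ge s_{j+1}|k|_{j+1}$.

For $j=d-1$ we stop. The leading part of \eqref{Eq:pend} then has the form \eqref{Eq:model} in the variables
$u=(\theta,J,\varphi,\eta)=(\varphi_d,p_d,\varphi_{d-1},p_{d-1})$.

{\bf 2. Restriction to the saddle.} Let $j<d-1$. Completing the square, write
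\[
\langle K_jp,p\rangle=\beta_j\Bigl(p_j+\sum_{i>j}b_ip_i\Bigr)^2+\langle K_{j+1}p',p'\rangle,
\qquad p'=(p_i)_{i>j}.
\]
Near $\varphi_j=0$ we use the canonical variables $\zeta_j=(\varphi_j,\ p_j+\sum b_ip_i)$,
$\varphi_i'=\varphi_i-b_i\varphi_j$ and $p'$, and expand in $\zeta_j$ as well. The leading part of
\eqref{Eq:pend} gives the linearized equation $\dot\zeta_j=B_j\zeta_j$, where $B_j$ has two real non-zero
eigenvalues. On terms linear in $\zeta_j$ the homological operator at $p'=0$ is given by $B_j$, so it is formally
invertible. We remove these terms order by order, using generating functions linear in $\zeta_j$. Let
$H_{j+1}$ be the restriction of the result to $\zeta_j=0$. It satisfies the inductive hypotheses.

\begin{lemma}[Non-degeneracy]\label{Le:nondeg}
Outside a negligible set all the numbers $a_j$ are locally constant and satisfy \eqref{Eq:aj}.
\end{lemma}

\begin{proof}
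Consider a small ball of jets on which this holds for $a_1,\dots,a_{j-1}$. The coefficients of $H_j$ are analytic
there. Use (N2) with $k=k_j$ and a small $c\ne0$. This changes $H_1$ by $r^{e}Z$ and terms of higher order, where
$e=|k_j|-4$ and $Z=\operatorname{Re}(c\,m_{k_j}e^{i\varphi_j})$.

Follow the change through a step $i<j$. Since $Z$ has zero mean, the shift of $p$ changes only at orders above
$e$. The scaling replaces $e$ by $e-a_i$, which is positive by Lemma~\ref{Le:basis}, and $Z$ by its value at $p=0$.
At this order the generating function changes by a term linear in $\zeta_i$, whose bracket with the leading
Hamiltonian vanishes at $\zeta_i=0$.

Hence the coefficient of $e^{i\varphi_j}$ that defines $a_j$ changes by a non-zero multiple of $c$ at the order
$|k_j|-4-\sum_{i<j}a_i$. So its expansion has a first term that does not vanish identically on the ball, and the
order of this term is less than $|k_j|$. We discard the zero set of that term.
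\end{proof}

\subsection{Invariant manifolds}

\begin{lemma}[Reduced maps]\label{Le:reduced}
Let $S^0$ lie outside the negligible sets above, let $H_*$ be the resulting Hamiltonian and let $\epsilon>0$. There
are a neighbourhood $\mathcal U$ of $S^0$ and $r_0>0$ such that the following holds for $r\le r_0$. Each $f_S$ with
$S\in\mathcal U$ has a locally invariant normally hyperbolic symplectic four-dimensional manifold $M_r$ on which $|z|$ is
comparable to $r$. In suitable coordinates the restrictions of $f_S$ to $M_r$ form a flexible family of
$\epsilon$-models.
\end{lemma}

\begin{proof}
{\bf 1. Truncation.} Fix a large $m$. We truncate the normal form, the shifts and the generating functions at
sufficiently high orders, and use the corresponding exact time-one flows. This gives coordinates
$(u,\zeta_1,\dots,\zeta_{d-2})$ that depend continuously on $r$ and on a finite jet of $S$. In them the symplectic form is
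a sum of standard forms multiplied by powers of $r$.

Let $u$ be bounded and $|\zeta|\le r$. Before each scaling the momenta are then bounded by a positive power of $r$. So the
truncation errors can be made $O(r^m)$. Put $\zeta=r^{m/2}\tilde\zeta$ with $|\tilde\zeta|\le1$. The terms of the
equations that are quadratic in $\zeta$ become $O(r^{m/2-m_0})$, where $m_0$ does not depend on $m$. Up to an error of this
size, $f_S$ is the composition of a rotation $\mathcal R$ in $\theta$ with the time-one map of
\begin{equation}\label{Eq:system}
\dot u=\Lambda_{d-1}\bigl(X_{H_*(S)}(u)+o(1)\bigr),\qquad
\frac{d\tilde\zeta_j}{dt}=\Lambda_j\bigl(B_j+o(1)\bigr)\tilde\zeta_j.
\end{equation}
Here $\Lambda_j=r^{2+(a_1+\dots+a_j)/2}$, and the terms $o(1)$ are functions of $u$ only. By analyticity the estimates hold
with any fixed number of derivatives, uniformly for $S$ near $S^0$. We take $m$ so large that the error is
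$o(\Lambda_{d-1})$.

{\bf 2. Centre manifolds.} For $d=2$ this step is empty. Otherwise $\Lambda_2=o(\Lambda_1)$, and the map has the form
$\mathcal R\circ(\id+\Lambda_1(B_1\tilde\zeta_1+o(1)))$. We cut off the term $o(1)$ near the boundary of the coordinate box.
The $\lfloor1/\Lambda_1\rfloor$-th iterate is then globally close to the product of $e^{B_1}$ and an isometry.

By the centre manifold theorem \cite{HPS}, the trajectories with bounded $\tilde\zeta_1$ form a graph over the other variables.
It is invariant under the modified map itself and is small in any prescribed $C^{l'}$-norm. The other equations in
\eqref{Eq:system} do not involve $\tilde\zeta_1$. So in a slightly smaller box the restricted map is again described by
\eqref{Eq:system}, with an error of the same size.

Repeating this for $\tilde\zeta_2,\dots,\tilde\zeta_{d-2}$ we get nested symplectic manifolds. The last one is $M_r$. It
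contains all trajectories that stay in a fixed smaller box. After division by a power of $r$, the symplectic form on $M_r$
differs from the standard one by an exact form $O(r^{m/2-m_0})$. Moser's homotopy method removes the difference by a change of
the same size. The restricted map $g_S$ is exact because $f_S$ is. For small $r$ and $\mathcal U$ it is an $\epsilon$-model with
$\Lambda=\Lambda_{d-1}$.

{\bf 3. Flexibility.} Let $\mathcal Q$ consist of the polynomials that vanish at the origin to an order higher than that of the
jets used above. Adding them to $S$ does not change the coordinates, and the centre manifolds depend smoothly on such parameters.

Given $P$ on $M_r$, extend it to each of the larger manifolds in turn, so that the differential vanishes on the symplectic normal
bundle and the support avoids the regions of the cut-offs. The flow of the final extension $\hat P$ preserves all these manifolds.
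By uniqueness $\Phi^\mu_{\hat P}\circ f_S$ has the same centre manifolds as $f_S$. Its reduced map is $\Phi^\mu_P\circ g_S$, up to a
constant factor in $\mu$.

Finally, $\partial_Qf_S=X_{\hat Q}\circ f_S$, where $\hat Q$ is $Q(x,\bar y)$ regarded as a function of the image point. A
$C^{l'}$ function that vanishes near the origin is a $C^{l'}$-limit on a real ball of elements of $\mathcal Q$. To see this, divide
it by a high power of $|z|^2$ and use the Weierstrass theorem. So $\hat Q$ approximates $\hat P$, and then $\partial_Qg_S$
approximates $X_P\circ g_S$.
\end{proof}

\section{Trajectories asymptotic to a resonant equilibrium\label{Se:asymptotic}}

\subsection{Symplectic maps}

We use the inclination lemma for normally hyperbolic manifolds \cite{Sa}, applied to $f^{-1}$. It states that if a disc of the
dimension of the stable leaves crosses $W^u(C)$ transversally at a point of $W^u(x)$, then its $n$-th preimage contains a disc whose
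distance to $W^s_{\mathrm{loc}}(F^{-n}x)$ tends to zero. The intermediate iterates stay near $C$ or near the backward trajectory of the
crossing point.

\begin{proof}[Proof of Theorem~\ref{Thm:maps}]
It is enough to work in a neighbourhood $\mathcal U$ from Lemma~\ref{Le:reduced}, with $\epsilon$ given by Theorem~\ref{Thm:drift}.
Outside a negligible subset of $\mathcal U$, the conclusion of that theorem holds for all rational $r\le r_0$. Fix such an $S$ and let
$f=f_S$.

{\bf 1. The cylinders.} The annulus $C_r\subset M_r$ is normally hyperbolic in the whole space, since the rates normal to $M_r$
dominate those within it. From now on its leaves are taken in the whole space and have dimension $d-1$.

At a regular homoclinic point both projections $\pi^{u,s}|_\Gamma$ are local diffeomorphisms. So within $M_r$ the stable leaf is
transverse to $W^u(C_r)$. Passing to the whole space adds the stable normal bundle of $M_r$ to the first tangent space and the unstable
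normal bundle to the second. Hence the intersection remains transverse.

The coordinate boxes depend continuously on $r$, and each cylinder contains all trajectories that stay near it. So if $r'$ is close enough
to $r$, an invariant subannulus of $C_r$ that contains $\{|J|\le1\}$ lies in the part $\{|J|<2\}$ of $C_{r'}$. Its leaves are the same for
$r$ and $r'$, since they are determined by exponential convergence. The required closeness is uniform on compact intervals of $r$. Thus we
can choose rational numbers $r_i$ decreasing to zero such that each pair $(r_i,r_{i+1})$ has this property.

{\bf 2. From one scale to the next.} Let $\mathcal W_i$ be an open set of the form $\{|z|<\const\cdot r_i\}$ that contains the boxes for
$r_i$ and $r_{i+1}$. Suppose that an open set $\mathcal V\subset\mathcal W_i$ meets the local stable leaf of a point on a KAM curve in the
part $\{|J|<1\}$ of $C_{r_i}$.

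Let $O$ be the set of all $y\in C_{r_{i+1}}$ for which some forward trajectory starts in $\mathcal V$, stays in $\mathcal W_i$ and lies on
the stable leaves of points of the orbit of $y$. This set is open and $F$-invariant. By minimality it contains the given KAM curve.

Let $x\in O$ be backward recurrent and let $y$ be its image under a scattering map. Apply the inclination lemma to $W^s(y)$ at the
homoclinic point. By recurrence its preimages accumulate on the stable leaf of every point of the orbit of $x$. So they meet $\mathcal V$,
and $y\in O$.

Let $U$ be the smallest set that contains $O$ and is invariant under $F^{\pm1}$ and the scattering maps. It is open. Almost every point of
the annulus is backward recurrent, the scattering maps preserve area, and countably many of them suffice. Therefore $U\setminus O$ has zero
area. By Theorem~\ref{Thm:drift} the set $U$ contains all KAM curves in the part $\{|J|<1\}$ of $C_{r_{i+1}}$. They have positive area, so
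$O$ meets one of them.

Consequently there are an open ball $\mathcal V'$ with closure in $\mathcal V$ and $n\ge1$ with two properties. The first $n$ iterates of the
closure stay in $\mathcal W_i$. The set $f^n(\mathcal V')$ satisfies the assumption made on $\mathcal V$, with $i+1$ in place of $i$.

{\bf 3. The limit.} Repeating Step~2 and pulling back, we obtain nested non-empty compact sets that do not contain the origin, and times
$n_i\to\infty$. A common point $z_+$ satisfies $f^n(z_+)\in\mathcal W_i$ for $n_i\le n\le n_{i+1}$. Hence $f^n(z_+)\to0$.

The maps $g_S^{-1}$ form a flexible family of models for $-H_*$. So the same argument gives $z_-$. The points $f^{-n}(z_-)$ tend to the origin
and their forward trajectories reach $z_-$, which proves the instability.
\end{proof}

\subsection{Hamiltonian flows}

\begin{proof}[Proof of Theorem~\ref{Thm:flows}]
After scaling time, $\omega$ is a primitive integer vector. The lattice $\mathcal L$ has rank $d=n-1\ge2$. Choose $k_0\in\Z^n$ with
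$k_0\cdot\omega=1$, and write $I=I'+p_0k_0$ with $\omega\cdot I'=0$. The angle conjugate to $p_0$ is $\varphi_0=k_0\cdot\vartheta$. By the
sign condition, $\mathcal C=\{I':I'_j>0\}$ is a non-empty open convex cone in $\mathcal L\otimes\R$.

Up to any prescribed order the normal form of $H$ is $p_0+\tilde h(\vartheta,I)$, where $\tilde h$ has the form \eqref{Eq:h} with harmonics
in $\mathcal L$. On the level $H=0$ it gives $p_0=-h$, where
\[
h=\tilde h(\vartheta,I'-hk_0).
\]
Near any ray of $\mathcal C$ the return map to $\{H=0,\ \varphi_0=0\}$ is exact symplectic and equals $\Phi^{2\pi}_h$ up to an arbitrarily high
order. A term of $h_\nu$ is a product of derivatives of some $\tilde h_{\nu_i}$ with $\sum(\nu_i-4)\le\nu-4$, and $\tilde h_\nu$ itself enters
linearly. So (N1) and (N2) hold.

Section~\ref{Se:reduction} now applies to the return map. Here $L=\id$, and $\Z^d$ is replaced by $\mathcal L$ with the norm induced from $\Z^n$.
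Only flexibility needs a comment. Let $\hat P$ be a function on the section. Extend it to a flow box just before the section as $\psi(t)\hat P$,
where $t$ is time and $\psi$ is a bump function with integral one, and cut it off away from the energy level. If we add $\mu$ times this function
to $H$, the first variation of the return map is $X_{\hat P}$ composed with that map. We approximate the function by elements of $\mathcal Q$ as
before.

The proof of Theorem~\ref{Thm:maps}, with the sets $\mathcal W_i$ intersected with a conic neighbourhood of the ray, gives trajectories of the return
map that tend to the origin. The return times are bounded, so the corresponding solutions also tend to the origin.
\end{proof}

\section{Conclusions}

In dimension four and higher, the adiabatic invariant at a fully resonant fixed point does not give permanent stability for a typical analytic map,
provided the resonances have order at least nine. This is so even when the invariant has a strict extremum and is conserved with exponential accuracy.
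Along some trajectories it drifts all the way to its value at the fixed point.

Our results do not settle Arnold's conjecture in full. For non-resonant frequencies no resonant ray reaches the origin, and a trajectory would have to
change resonance infinitely often. We also do not cover resonances of order at most eight. For orders five to eight the missing ingredient is
\eqref{Eq:two}, which makes each averaged potential a single cosine. Finally, the proof is qualitative and gives no upper bound for the time of drift.

\end{document}
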